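\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{qu}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathcal M}

\begin{document}

\title[The Duffin--Schaeffer problem on manifolds]{The Duffin--Schaeffer problem on manifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M\subset\R^n$ be a real analytic manifold of positive codimension to which no complex hyperplane is tangent along a subset of codimension less than nine. We prove that for every function $\psi$, monotonic or not, almost all or almost no points of $\M$ are simultaneously $\psi$-approximable according as $\sum\psi(q)^n$ diverges or converges, and we count the solutions asymptotically. This settles the Duffin--Schaeffer conjecture for manifolds in the case of non-degenerate smooth complete intersections of dimension at least nine, among others. We also prove the zero-full law on almost every affine image of any non-degenerate manifold other than a curve. The main tool is an extension of the Kleinbock--Margulis theorem to integer points on an algebraic cone.
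\end{abstract}
\maketitle

\section{Introduction}\label{s1}

For $n\in\N$ and a function $\psi:\N\to[0,\infty)$, put
$$
\mathscr S_n(\psi):=\{y\in\R^n:\|qy\|<\psi(q)\text{ for infinitely many }q\in\N\},
$$
where $\|\cdot\|$ is the distance to $\Z^n$ in the supremum norm. This set is null when the series
\begin{equation}\label{series}
\sum_{q=1}^\infty\psi(q)^n
\end{equation}
converges. When the series diverges, Khintchine proved that the set has full measure provided that $\psi$ is decreasing, and Gallagher \cite{Ga} removed this proviso for $n\ge2$. For $n=1$ it cannot be removed, and the correct statement is the conjecture of Duffin and Schaeffer, proved by Koukoulopoulos and Maynard \cite{KoM}.

Now let $\M\subset\R^n$ be a submanifold of dimension $d<n$, with its induced measure. It is \emph{non-degenerate} at a point if the partial derivatives of all positive orders of a local parametrisation span $\R^n$ there. For decreasing $\psi$, Khintchine's theorem is known on all non-degenerate manifolds through the works \cite{BDV,VV,Be,BY,BD}. These count rational points near $\M$ on average over the denominator, which is not enough when $\psi$ is supported on an arbitrary sparse set. For general $\psi$, the convergence half was obtained under conditions on the second derivatives in \cite{DRV,BVVZ,Si}, and for the parabola by Huang \cite{Hu}. In the same paper Huang raised the divergence problem, under the name of the \emph{Duffin--Schaeffer conjecture for manifolds}: does the divergence of $\sum(\varphi(q)\psi(q)/q)^n$ imply that almost every point of $\M$ lies in $\mathscr S_n(\psi)$?

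Let us say that $\M$ is of \emph{Duffin--Schaeffer type} if, for every $\psi$, the set $\mathscr S_n(\psi)\cap\M$ is null or of full measure in $\M$ according as \eqref{series} converges or diverges. Such a manifold is of strong Khintchine type for convergence in the sense of \cite{Si}, and it satisfies the conjecture because $\varphi(q)\le q$.

The work in the literature closest to the divergence problem appears to be that of Chow and Yu \cite{CY}. They transfer second moments from Lebesgue measure to hypersurfaces of non-zero Gaussian curvature in $\R^n$, $n\ge5$, and deduce a multiplicative divergence theorem for decreasing $\psi$. Their variance estimate uses Fourier decay of order $|\xi|^{-2}$ for the surface measure. Nothing like this holds in high codimension. If $d$ is fixed and $n$ grows, there are hyperplanes having ever higher contact with $\M$, and the exponent of uniform decay tends to zero.

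Our hypothesis places no restriction on the order of contact, but only on the size of the contact locus. Suppose that $\M$ is real analytic. It is covered by charts $f:U\to\M$, where $U\subset\R^d$ is an open ball and $f$ extends holomorphically to a connected open set $\Omega\subset\C^d$ containing $U$. We say that $\M$ has \emph{tangency codimension at least $c$} if the charts can be chosen so that
\begin{equation}\label{tang}
\operatorname{codim}\{z\in\Omega:\nabla(a\cdot f)(z)=0\}\ge c\qquad\text{for all }a\in\C^n\setminus\{0\}.
\end{equation}
The empty set is given infinite codimension. For $c=1$ this is ordinary non-degeneracy, and for larger $c$ it resembles Birch's condition on systems of forms \cite{Bi}. Since $d<n$, it forces $d\ge c$.

\begin{thm}\label{t1}
Every real analytic submanifold of $\R^n$ of dimension less than $n$ and of tangency codimension at least $9$ is of Duffin--Schaeffer type.
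\end{thm}

The main point is that the number $9$ does not grow with $n$. In the following two families the sets in \eqref{tang} are discrete, so the theorem applies whenever $9\le d<n$.

The first consists of the sums $f(x)=\gamma_1(x_1)+\dots+\gamma_d(x_d)$ of non-degenerate analytic curves, wherever $f$ is an embedding. For instance, given $n\ge10$ and any $\psi$ for which \eqref{series} diverges, the system
$$
\|q(x_1^j+\dots+x_9^j)\|<\psi(q)\qquad(1\le j\le n)
$$
has infinitely many solutions $q$ for almost all $x\in\R^9$.

The second consists of the real affine parts of smooth complete intersections $F_1=\dots=F_{n-d}=0$ in $\mathbb P^n(\C)$, where the $F_i$ are real forms of degree at least two. To see this, note that $a\cdot f$ is constant on each component of its critical set. A component of positive dimension would therefore give a hyperplane tangent to the variety along an irreducible projective curve. On that curve the coefficient vector of the hyperplane would equal $\sum\lambda_i\nabla F_i$, where $\lambda_i$ is a section of $\mathcal O(1-\deg F_i)$. All such sections vanish, which is a contradiction.

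Theorem \ref{t1} follows on applying to $\min(\psi,\frac12)$ a more precise result, which also allows an arbitrary moving target.

\begin{thm}\label{t2}
Let $\M$ be as in Theorem \ref{t1}. Let $\psi:\N\to[0,\frac12]$ be any function and $(\theta_q)$ any sequence in $\R^n$, and put $\Psi(Q)=\sum_{q\le Q}(2\psi(q))^n$. Then for every $\varepsilon>0$ and almost every $y\in\M$,
$$
\#\{q\le Q:\|qy-\theta_q\|<\psi(q)\}=\Psi(Q)+O\big(1+\Psi(Q)^{\frac{n+1}{n+2}+\varepsilon}\big),
$$
with an implied constant independent of $Q$.
\end{thm}

If the manifold may be put in general position, then ordinary non-degeneracy suffices in every dimension except one.

\begin{thm}\label{t3}
Let $\M\subset\R^n$ be a $C^\infty$ submanifold of dimension $2\le d<n$ which is non-degenerate almost everywhere. Then $B\M+y$ is of Duffin--Schaeffer type for almost every $(B,y)\in\mathrm{GL}_n(\R)\times\R^n$.
\end{thm}

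For a single $\psi$ this would follow from the theorems of Gallagher and Fubini. The content of Theorem \ref{t3} is that one null set of affine maps serves for all $\psi$ at once.

To prove Theorem \ref{t2} we need to know that, at almost every point of $\M$, two independent integral linear forms never have nearly parallel gradients. This is a linear problem for the vector $k\wedge k'$, where $k,k'\in\Z^n$. However, the space $\bigwedge^2\R^n$ has dimension about $n^2/2$, which is far too large, and we must use the fact that $k\wedge k'$ lies on a cone of dimension $2n-3$. The next theorem does this for an arbitrary cone. Throughout, $|\cdot|$ denotes the Euclidean norm of a vector or the Lebesgue measure of a set.

\begin{thm}\label{t4}
Let $\Omega\subset\C^d$ be a connected open set containing a non-empty open subset $U$ of $\R^d$. Let $L$ be a matrix with $N$ columns whose entries are holomorphic on $\Omega$ and real on $U$. Let $X\subset\C^N$ be the zero set of a family of real homogeneous polynomials, and let $c$ be an integer with $1\le c\le\dim X$. Suppose that
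$$
\operatorname{codim}\{z\in\Omega:L(z)w=0\}\ge c\qquad\text{for all }w\in X\setminus\{0\}.
$$
Then for every $\kappa>(\dim X)/c$ and almost every $x\in U$,
$$
|L(x)w|\gg_{x,\kappa}|w|^{1-\kappa}\qquad\text{for all non-zero }w\in X\cap\Z^N.
$$
\end{thm}

When $X=\C^N$ and $L=(1,f)$ is a single row, this is the extremality of non-degenerate analytic manifolds, due to Kleinbock and Margulis \cite{KM}, whose non-divergence estimate we use. In general it is a metric counterpart of the subspace theorems on projective varieties of Faltings--W\"ustholz \cite{FW}, Evertse--Ferretti \cite{EF} and Corvaja--Zannier \cite{CZ}. The idea of filtering forms of large degree by their order of vanishing comes from those papers. The use of a most destabilising sublattice in the linear metric theory can be found in the work of de Saxc\'e \cite{dS} and Breuillard--de Saxc\'e \cite{BS}.

Theorem \ref{t4} is established in \S\ref{s2}. In \S\ref{s3} we derive from it a large sieve inequality on $\M$, and then Theorem \ref{t2}. Theorem \ref{t3} is proved in \S\ref{s4}, and \S\ref{s5} describes what remains open.

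\section{The proof of Theorem \ref{t4}}\label{s2}

We need the following form of \cite[Proposition 3.4 and Theorem 4.1]{KM}.

\begin{lem}\label{l1}
Let $h\in\N$, and let $\mathcal F$ be a finite-dimensional real vector space of functions holomorphic on $\Omega$ and real on $U$. Every point of $U$ is the centre of an open ball $B$, with closure in $U$, for which there exist $C,\alpha>0$ with the following property.

Let $\mathscr P$ be a partially ordered set whose chains have at most $h$ elements. For $\Delta\in\mathscr P$ let $\phi_\Delta\in\mathcal F$ satisfy $\sup_B|\phi_\Delta|\ge1$, and suppose that at each $x\in U$ only finitely many $\Delta$ have $|\phi_\Delta(x)|<1$. Let $0<\sigma<1$. Then for each $x\in B$ outside a set of measure at most $C\sigma^\alpha$ there is a chain $\Sigma\subset\mathscr P$, possibly empty, such that $|\phi_\Delta(x)|\le1$ for all $\Delta\in\Sigma$, and $|\phi_\Delta(x)|\ge\sigma$ for all $\Delta\in\mathscr P$ comparable with every member of $\Sigma$.
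\end{lem}

Fix $\kappa>(\dim X)/c$. The next lemma provides auxiliary forms on every subcone of $X$, reduced or not.

\begin{lem}\label{l2}
Let $I\subset\R[w_1,\dots,w_N]$ be a homogeneous ideal whose complex zero set $Y$ lies in $X$ and contains a non-zero point, and put $R=\R[w]/I$. There are integers $D,h\ge1$ and $a_1,\dots,a_h\in[0,D]$, and forms $P_1(x;w),\dots,P_h(x;w)$ of degree $D$ in $w$, whose coefficients are real polynomials of degree at most $D$ in the entries of $L(x)$, such that
\begin{enumerate}
\item[(a)] for almost every $x\in U$ the $P_i(x;\cdot)$ give a basis of the graded piece $R_D$;
\item[(b)] $|P_i(x;w)|\ll|L(x)w|^{a_i}|w|^{D-a_i}$ for $x\in U$ and $w\in\R^N$;
\item[(c)] $\kappa(a_1+\dots+a_h)>hD$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s=\dim Y$ and $b=\min(c,s)$, so that $b/s\ge c/\dim X>1/\kappa$. Fibring over $\mathbb P(Y)$, we see that the analytic set
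$$
Z=\{(z,[w])\in\Omega\times\mathbb P(Y):L(z)w=0\}
$$
is empty or has dimension at most $s-1+d-c$. The projection $Z\to\Omega$ is proper. By the semicontinuity of fibre dimension and Remmert's proper mapping theorem, the points $z$ whose fibre is non-empty and of dimension at least $s-b$ form an analytic subset of $\Omega$. This subset is not all of $\Omega$, since otherwise $\dim Z\ge d+s-b$. Hence it does not contain $U$, and there is $x_0\in U$ with
\begin{equation}\label{fibre}
\dim(Y\cap\ker L(x_0))\le s-b.
\end{equation}

Choose real linear forms $l_1,\dots,l_s$ successively, so that $l_j$ vanishes identically on no component of dimension $s-j+1$ of $Y\cap\{l_1=\dots=l_{j-1}=0\}$. By \eqref{fibre}, for $j\le b$ we may take $l_j(w)=\lambda_j\cdot L(x_0)w$ with a real vector $\lambda_j$. The $l_j$ have no common zero on $Y\setminus\{0\}$. Thus $R$ is a finitely generated graded module over a polynomial ring $S$ in $s$ variables, which act as $l_1,\dots,l_s$. Its rank $t$ is positive, because $R$ has dimension $s$.

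Take forms $G_1,\dots,G_t$ whose classes in $R$ are linearly independent over $S$. The quotient of $R$ by their span is a torsion module, so its part of degree $D$ has dimension $o(D^{s-1})$ as $D\to\infty$. Put $h=\dim R_D$. The products
$$
G_j\,l_1^{\beta_1}\cdots l_s^{\beta_s},\qquad\beta_1+\dots+\beta_s=D-\deg G_j,
$$
are therefore $(1-o(1))h$ linearly independent elements of $R_D$. Give such a product the weight $\beta_1+\dots+\beta_b$, and complete the products to a basis by forms of weight $0$. By symmetry among the $\beta_i$, the weights $a_i$ have sum $(b/s+o(1))hD$. This gives (c) once $D$ is large.

Finally, replace $x_0$ by $x$ in $l_1,\dots,l_b$. The resulting forms satisfy (b). Their determinant in $R_D$ extends holomorphically to $\Omega$ and is non-zero at $x_0$, which gives (a).
\end{proof}

Fix a compact set $U_0\subset U$. For $H\ge1$ and a set $W$ of non-zero points of $X\cap\Z^N$ of norm at most $H$, let
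$$
E(H,W)=\{x\in U_0:|L(x)w|\le H^{1-\kappa}\text{ for some }w\in W\}.
$$
We claim that there is $\gamma>0$ such that, uniformly in $W$,
\begin{equation}\label{claim}
|E(H,W)|\ll H^{-\gamma}.
\end{equation}
The theorem follows from this by the Borel--Cantelli lemma, with $H$ running over the powers of two, since for each individual $w$ we have $L(x)w\ne0$ almost everywhere.

Call a sequence $(H_\nu,W_\nu)$ \emph{bad} if $H_\nu\to\infty$ and $|E(H_\nu,W_\nu)|\ge H_\nu^{-o(1)}$. Suppose that \eqref{claim} fails, so that a bad sequence exists. Given a bad sequence, let $I_\nu$ be the ideal generated by the real forms vanishing on $W_\nu$. By compactness of the Grassmannians and a diagonal argument, there is a subsequence along which each graded piece $(I_\nu)_D$ eventually has constant dimension and converges to a subspace $I_D$. Then $I=\bigoplus_DI_D$ is a homogeneous ideal containing the equations of $X$.

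As $\R[w]$ is Noetherian, we may choose $I$ maximal among all the ideals that arise in this way from bad sequences. Fix a bad sequence with limit $I$. We shall construct another whose limit is strictly larger.

No $I_D$ contains all forms of degree $D$, since $W_\nu\ne\emptyset$. So by the Nullstellensatz Lemma \ref{l2} applies to $I$. With the data that it provides, define $\eta>0$ by
$$
\kappa(a_1+\dots+a_h)=h(D+2\eta).
$$
Let $\mathcal F$ be the space of real polynomials of degree at most $2hD$ in the entries of $L$. Cover $U_0$ by finitely many balls as in Lemma \ref{l1}. After passing to a subsequence, one of these balls $B$ satisfies $|E(H_\nu,W_\nu)\cap B|\ge H_\nu^{-o(1)}$. Let $\nu$ be large and write $H=H_\nu$.

Let $v(w)$ be the vector of all monomials of degree $D$ in $w$, and identify a form $P$ of degree $D$ with its coefficient vector, so that $P(w)=P\cdot v(w)$. The vectors $v(w)$, $w\in W_\nu$, span $(I_\nu)_D^\perp$, which has dimension $h$. Let $\Lambda$ be the lattice of integer points of this space. It has rank $h$ and covolume at least $1$. Define a linear map on $(I_\nu)_D^\perp$ by
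$$
T(x)v=H^{-D-\eta}\big(v,\ H^{\kappa a_1}P_1(x)\cdot v,\ \dots,\ H^{\kappa a_h}P_h(x)\cdot v\big).
$$
By (b),
\begin{equation}\label{short}
|T(x)v(w)|\ll H^{-\eta}\qquad\text{if }w\in W_\nu\text{ and }|L(x)w|\le H^{1-\kappa}.
\end{equation}

For a subgroup $\Delta\subset\Lambda$, let $V_\Delta(x)$ be the covolume of $T(x)\Delta$ in its span, with $V_{\{0\}}=1$. Then $V_\Delta^2\in\mathcal F$. Since $|T(x)v|\ge H^{-D-\eta}|v|$, only finitely many $\Delta$ have $\inf_UV_\Delta$ below any given bound. In particular, among the primitive subgroups of $\Lambda$, including $\{0\}$, there is one, say $\Gamma$, which minimises $\sup_BV_\Gamma$.

We have $\Gamma\ne\Lambda$. Indeed, fix $x_1\in B$ at which (a) holds, and let $u_1,\dots,u_h$ be an orthonormal basis of $(I_\nu)_D^\perp$. As $\nu\to\infty$, the quantity $|\det(P_i(x_1)\cdot u_j)|$ tends to a positive limit. Hence
$$
V_\Lambda(x_1)\gg H^{\kappa(a_1+\dots+a_h)-h(D+\eta)}=H^{h\eta},
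$$
which exceeds $V_{\{0\}}$ for large $\nu$.

Apply Lemma \ref{l1} to the primitive subgroups $\Delta\supsetneq\Gamma$, ordered by inclusion, with
$$
\phi_\Delta=V_\Delta^2\big/\sup\nolimits_BV_\Gamma^2,\qquad\sigma=H^{-\eta}.
$$
The hypotheses hold by the choice of $\Gamma$ and the finiteness noted above. Let $x\in B$ lie outside the exceptional set, let $\Sigma$ be its chain, and let $v\in\Lambda\setminus\Gamma$. Take the largest member $\Delta$ of $\Sigma\cup\{\Gamma\}$ not containing $v$, and let $\Delta'$ be the smallest primitive subgroup containing $\Delta$ and $v$. Then $\Delta'$ is comparable with every member of $\Sigma$. Also $\phi_\Delta(x)\le1$, even when $\Delta=\Gamma$. Thus
$$
H^{-\eta}\le\phi_{\Delta'}(x)\le\phi_\Delta(x)|T(x)v|^2\le|T(x)v|^2.
$$
For large $H$ it follows that, at such an $x$, every $w$ as in \eqref{short} has $v(w)\in\Gamma$.

Put $W_\nu'=\{w\in W_\nu:v(w)\in\Gamma\}$. We have shown that
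$$
|E(H_\nu,W_\nu')|\ge|E(H_\nu,W_\nu)\cap B|-CH_\nu^{-\alpha\eta},
$$
so $(H_\nu,W_\nu')$ is again bad. The ideal of $W_\nu'$ contains $I_\nu$, and its part of degree $D$ has codimension at most $\operatorname{rank}\Gamma<h$. Any limit of these ideals therefore strictly contains $I$. This contradiction proves \eqref{claim}, and with it Theorem \ref{t4}.

\section{The proof of Theorem \ref{t2}}\label{s3}

We work in a chart $f:U\to\M$ satisfying \eqref{tang} with $c=9$. In particular $n\ge10$. Let $A(z)$ be the $d\times n$ matrix with $A(z)a=\nabla(a\cdot f)(z)$, and put
$$
\kappa=\frac n4-\frac13.
$$

\begin{lem}\label{l3}
For almost every $x\in U$ the following hold, with implied constants depending on $x$. For all linearly independent $k,k'\in\Z^n$,
\begin{equation}\label{angle}
|A(x)k\wedge A(x)k'|\gg|k\wedge k'|^{1-\kappa}.
\end{equation}
For all $K\ge1$ and $\rho>0$,
\begin{equation}\label{slab}
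\#\{k\in\Z^n:|k|\le K,\ |A(x)k|\le\rho K\}\ll1+K^{n+\frac12}\rho^2.
\end{equation}
\end{lem}

\begin{proof}
The decomposable vectors in $\bigwedge^2\C^n$ form a cone $X$ of dimension $2n-3$. If $a\wedge b\ne0$, the set on which $A(z)a\wedge A(z)b=0$ is the projection of
$$
\{(z,[s:t])\in\Omega\times\mathbb P^1:A(z)(sa+tb)=0\},
$$
which has dimension at most $d-8$ by \eqref{tang}. Since $\kappa>(2n-3)/8$, Theorem \ref{t4} with $L=\bigwedge^2A$ and $c=8$ gives \eqref{angle}.

Next let $B$ be a variable $2\times d$ matrix. For $a\ne0$, the set of $(z,B)$ with $BA(z)a=0$ has codimension at least $2$, as one sees by separating the cases $A(z)a=0$ and $A(z)a\ne0$. Apply Theorem \ref{t4} in the variables $(x,B)$, with $X=\C^n$, $c=2$ and the exponent $\frac n2+\frac14$. By Fubini's theorem, for almost every $x$ there is a real $B$ such that the points $BA(x)k\in\R^2$ with $|k|\le K$ are at mutual distances $\gg K^{\frac34-\frac n2}$. Counting those in a disc of radius $O(\rho K)$ gives \eqref{slab}.
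\end{proof}

Up to a null set, $U$ is a countable union of compact sets on which \eqref{angle} and \eqref{slab} hold uniformly. It suffices to work on one such set $G$, and implied constants may now depend on it.

Let $\mathcal K$ contain one vector from each pair $\pm k$ of primitive vectors in $\Z^n$. Below, $K$ runs over $1,2,4,\dots$, the notation $k\sim K$ means that $k\in\mathcal K$ and $K\le|k|<2K$, and $e(t)=e^{2\pi it}$. We shall use the inequality
\begin{equation}\label{wedge}
|mk-m'k'|\ge|k\wedge k'|\max\left(\frac{|m|}{|k'|},\frac{|m'|}{|k|}\right),
\end{equation}
which is obtained by taking exterior products with $k'$ and with $k$.

\begin{lem}\label{l4}
For $k\in\mathcal K$ let $F_k(t)=\sum_m\widehat F_k(m)e(mt)$ be trigonometric polynomials, all but finitely many zero, such that $\widehat F_k(m)=0$ unless $|m|\ge|k|^{n-\frac14}$. Then
$$
\int_G\Big|\sum_{k\in\mathcal K}F_k(k\cdot f(x))\Big|^2dx\ll\sum_KK^n\max_{k\sim K}\|F_k\|_2^2,
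$$
where $\|\cdot\|_2$ is the norm of $L^2(\R/\Z)$.
\end{lem}

\begin{proof}
Let $\lambda>0$ be a small constant, so that everything below takes place in a fixed closed ball inside $U$. Put $r_k=\lambda|k|^{-2\kappa}$, and let $G_k$ be the $r_k$-neighbourhood of $G$. Choose smooth functions $0\le\chi_k\le1$, equal to $1$ on $G$ and supported in $G_k$, with $\partial^\beta\chi_k\ll_\beta r_k^{-|\beta|}$.

Suppose that $k'\in\Z^n$ is independent of $k$ and $|k'|\le|k|$. By \eqref{angle} and the Lipschitz continuity of $\bigwedge^2A$, we have $|A(x)k\wedge A(x)k'|\gg r_k|k\wedge k'|$ throughout $G_k$, provided that $\lambda$ is small. As $A(x)$ is bounded, it follows that
\begin{equation}\label{grad}
|A(x)\xi|\gg r_k|\xi|\qquad(x\in G_k,\ \xi\in\R k+\R k').
\end{equation}
The integral in the lemma is at most $\int|\sum_k\chi_kF_k(k\cdot f)|^2$, and we expand the square.

\emph{The terms with $k\ne k'$.} We may assume that $|k'|\le|k|$. Let $m,m'$ be frequencies of $F_k,F_{k'}$, and put $\xi=mk-m'k'$ and $T=\max(|m|,|m'|)$. By \eqref{wedge} and the hypothesis on $m$,
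$$
|\xi|r_k^2\gg T|k|^{-1-4\kappa}=T|k|^{-n+\frac13}\ge T^{\frac1{12n}}.
$$
The phase $\phi=\xi\cdot f/|\xi|$ has bounded derivatives, and $|\nabla\phi|\gg r_k$ on $G_k$ by \eqref{grad}. Hence $\partial^\beta(\nabla\phi/|\nabla\phi|^2)\ll_\beta r_k^{-1-|\beta|}$ there. Integrating by parts $j$ times gives
$$
\int\chi_k\chi_{k'}\,e(\xi\cdot f)\,dx\ll_j(|\xi|r_k^2)^{-j}\ll_jT^{-\frac j{12n}}.
$$
There are $O(T^{2n+1})$ quadruples $(k,k',m,m')$ with a given $T$. Taking $j$ large, we find that all these terms together contribute $O(\max_k\|F_k\|_2^2)$.

\emph{The terms with $k=k'$.} Let $k\sim K$. Apply \eqref{grad} with $\xi=k$ and a suitable coordinate vector as $k'$. It shows that each $x\in G_k$ satisfies $\rho K\le|A(x)k|<2\rho K$ for some $\rho\in2^{\Z}$ with $K^{-2\kappa}\ll\rho\ll1$. For each such $\rho$ fix a tiling of $\R^d$ by cubes of side $\lambda\rho$, and let $\mathcal C(k,\rho)$ be the set of cubes containing such a point $x$.

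If $\lambda$ is small, then throughout a cube $C\in\mathcal C(k,\rho)$ we have $|A(x)k|\asymp\rho K$, and one fixed partial derivative of $k\cdot f$ has modulus $\asymp\rho K$. Along a segment of $C$ in that direction, $k\cdot f$ traverses an interval of length $O(\rho^2K)$ monotonically. A change of variable gives
$$
\int_C|F_k(k\cdot f)|^2dx\ll\rho^d\left(1+\frac1{K\rho^2}\right)\|F_k\|_2^2.
$$
For fixed $k$, a point lies in these cubes for only $O(1)$ values of $\rho$, so that $\sum_\rho\rho^d\,\#\mathcal C(k,\rho)\ll1$.

On the other hand, fix $\rho$ and a cube which occurs for some $k\sim K$. It lies within $O(\rho)$ of a point $x\in G$, and every $k\sim K$ for which it occurs satisfies $|A(x)k|\ll\rho K$. So \eqref{slab} gives
$$
\sum_{k\sim K}\rho^d\,\#\mathcal C(k,\rho)\ll1+K^{n+\frac12}\rho^2.
$$
Since $\rho^{-2}\ll K^{n-\frac43}$ and there are $O(\log2K)$ values of $\rho$, we obtain
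$$
\sum_{k\sim K}\sum_\rho\rho^d\left(1+\frac1{K\rho^2}\right)\#\mathcal C(k,\rho)\ll K^n+\sum_\rho\left(\frac1{K\rho^2}+K^{n-\frac12}\right)\ll K^n.
$$
Summing over $K$ completes the proof.
\end{proof}

We also need a standard variance lemma. It follows from \cite[Lemma 1.5]{Ha} when $\sum b_q=\infty$, and from monotone convergence otherwise.

\begin{lem}\label{l5}
Let $Z_q$ be non-negative measurable functions on a finite measure space, and let $0\le a_q\le b_q$ with $a_q$ bounded. Suppose that $\int(\sum_{q\in S}(Z_q-a_q))^2\ll\sum_{q\in S}b_q$ for all finite intervals $S\subset\N$. Then for every $\varepsilon>0$, almost everywhere,
$$
\sum_{q\le Q}(Z_q-a_q)\ll1+\Big(\sum_{q\le Q}b_q\Big)^{\frac12+\varepsilon}.
$$
\end{lem}

We now prove Theorem \ref{t2}. Put $\tau=(n-\frac18)^{-1}$, so that $\sum q^{-n\tau}<\infty$. Finitely many $q$ may be ignored throughout. Assume first that
\begin{equation}\label{lower}
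\psi(q)\ge q^{-\tau}\qquad\text{for all large }q.
\end{equation}
Write $\Psi_q=1+\Psi(q)$ and
$$
J_q=\left\lceil\min\big(q^\tau,\ \Psi_q^{\frac1{n+2}}/\psi(q)\big)\right\rceil,
$$
so that $J_q\psi(q)\ge1$. Let $S^\pm$ be Selberg's majorant and minorant for the interval $(-\psi(q),\psi(q))$ modulo one \cite[Chapter 1]{Mo}. They have degree at most $J_q$ and means $2\psi(q)\pm(J_q+1)^{-1}$. Define non-negative trigonometric polynomials on $\R^n/\Z^n$ by
\begin{equation}\label{uv}
u_q(\theta_q+y)=\prod_{i=1}^nS^+(y_i),\qquad v_q(\theta_q+y)=\sum_{i=1}^n(S^+-S^-)(y_i)\prod_{j\ne i}S^+(y_j).
\end{equation}
By telescoping the product, the indicator function of $\|y-\theta_q\|<\psi(q)$ lies between $u_q-v_q$ and $u_q$. Moreover
\begin{equation}\label{means}
\widehat u_q(0)=(2\psi(q))^n+O\big(\psi(q)^{n-1}/J_q\big),\qquad\widehat v_q(0)\ll\psi(q)^{n-1}/J_q.
\end{equation}

Let $(g_q)$ be either $(u_q)$ or $(v_q)$. By non-negativity, all Fourier coefficients of $g_q$ are $O(\psi(q)^n)$, and they vanish outside the ball of radius $\sqrt nJ_q$. For a finite set $S$ of denominators we have
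$$
\sum_{q\in S}\big(g_q(qy)-\widehat g_q(0)\big)=\sum_{k\in\mathcal K}F_k(k\cdot y),\qquad\widehat F_k(m)=\sum_{\substack{q\in S,\ j\ne0\\qj=m}}\widehat g_q(jk).
$$
Cauchy's inequality with the weights $|j|^{3/2}$ gives
$$
\|F_k\|_2^2\ll\sum_{q\in S}\sum_{j\ne0}|j|^{\frac32}|\widehat g_q(jk)|^2\ll\sum_{\substack{q\in S\\|k|\le\sqrt nJ_q}}\psi(q)^{2n}\left(\frac{J_q}{|k|}\right)^{\frac52}.
$$
Hence, using only that $n\ge3$,
\begin{equation}\label{norms}
\sum_KK^n\max_{k\sim K}\|F_k\|_2^2\ll\sum_{q\in S}\psi(q)^{2n}J_q^n.
\end{equation}
A non-zero term of $\widehat F_k(m)$ has $|k|\ll q^\tau$, and so $|k|^{n-\frac14}\le q\le|m|$ when $q$ is large. Lemma \ref{l4} therefore gives
$$
\int_G\Big|\sum_{q\in S}\big(g_q(qf(x))-\widehat g_q(0)\big)\Big|^2dx\ll\sum_{q\in S}\psi(q)^n\Psi_q^{\frac n{n+2}}.
$$
By Lemma \ref{l5}, for almost every $x\in G$,
$$
\sum_{q\le Q}g_q(qf(x))=\sum_{q\le Q}\widehat g_q(0)+O\big(\Psi_Q^{\frac{n+1}{n+2}+\varepsilon}\big).
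$$
The errors in \eqref{means} contribute at most a constant times
$$
\sum_{q\le Q}\psi(q)^n\Psi_q^{-\frac1{n+2}}+\sum_{q\le Q}\psi(q)^{n-1}q^{-\tau}\ll\Psi_Q^{\frac{n+1}{n+2}}+\Psi_Q^{\frac{n-1}n},
$$
by comparison with an integral and by H\"older's inequality. This proves the theorem under \eqref{lower}.

In particular, $\|qy-\theta_q\|<q^{-\tau}$ has only finitely many solutions for almost every $y\in\M$. Thus, for general $\psi$, replacing $\psi(q)$ by $\max(\psi(q),q^{-\tau})$ for large $q$ changes $\Psi(Q)$ by $O(1)$, and changes the counting function by $O(1)$ almost everywhere. This removes the assumption \eqref{lower}.

\section{The proof of Theorem \ref{t3}}\label{s4}

Here $n\ge3$. Let $\mu$ be a probability measure on $\M$ with a smooth density, compactly supported in the open set of non-degenerate points. Countably many such measures account for almost all of $\M$, so it suffices to consider one. Write $\widehat\mu(\xi)=\int e(\xi\cdot z)\,d\mu(z)$. There is $\alpha\in(0,1)$ such that
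\begin{equation}\label{decay}
|\widehat\mu(\xi)|\ll|\xi|^{-\alpha},\qquad\int_{|\xi|\le R}|\widehat\mu(\xi)|^2d\xi\ll R^{n-2}\quad(R\ge1).
\end{equation}
The first bound is \cite[Chapter VIII, \S3.2]{St}. The second follows from Plancherel's theorem, because balls of radius $r$ have $\mu$-measure $O(r^2)$.

Choose $B$ uniformly at random from a closed Euclidean ball contained in $\mathrm{GL}_n(\R)$, and independently $y$ from $[0,1]^n$. This suffices, as $\mathscr S_n(\psi)$ is $\Z^n$-periodic. Let $\nu$ be the image of $\mu$ under $z\mapsto Bz+y$, so that $\widehat\nu(\xi)=e(\xi\cdot y)\widehat\mu(B^{\mathsf T}\xi)$. The random vector $B^{\mathsf T}\xi/|\xi|$ has bounded density and bounded support, uniformly in $\xi$. By orthogonality in $y$ and \eqref{decay}, every finite sum over non-zero $\xi\in\Z^n$ satisfies
\begin{equation}\label{orth}
\mathbb E\Big|\sum_\xi b(\xi)\widehat\nu(\xi)\Big|^2\ll\sum_\xi\frac{|b(\xi)|^2}{|\xi|^2}.
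\end{equation}

For $K=2,4,8,\dots$, form the polynomials $u,v$ of \eqref{uv} with centre $0$, radius $1/K$ and degree $C_nK$, where $C_n$ is a large integer. By \eqref{means}, the majorant $u$ and the minorant $u-v$ both have mean $\asymp K^{-n}$. Let $(g_K)$ denote either of these two families. The Fourier coefficients of $g_K$ are $O(K^{-n})$ and are supported on $|k|\ll K$. We keep the notation $\tau=(n-\frac18)^{-1}$.

\begin{lem}\label{l6}
Almost surely the following holds. For every finite set $S\subset\N$ and every choice of powers of two $2\le K_q\le q^\tau$ $(q\in S)$,
$$
V:=\int\Big|\sum_{q\in S}\big(g_{K_q}(qz)-\widehat g_{K_q}(0)\big)\Big|^2d\nu(z)\ll\Phi^{2-\frac\alpha4},\qquad\Phi:=1+\sum_{q\in S}K_q^{-n},
$$
with an implied constant independent of $S$ and of the $K_q$.
\end{lem}

The theorem follows from this lemma. If \eqref{series} converges, we may increase $\psi(q)$, for large $q$, to a number $1/K_q$ as above, keeping the series convergent. The lemma for the majorants then shows that $\sum_q\nu\{z:\|qz\|<\psi(q)\}<\infty$, so $\mathscr S_n(\psi)$ is $\nu$-null. If \eqref{series} diverges, we discard the small $q$ and those with $\psi(q)<2q^{-\tau}$, and decrease the remaining $\psi(q)$ to numbers $1/K_q$ as above, keeping the series divergent. The lemma for the minorants and Chebyshev's inequality show that, once $\Phi$ is large, there are $\gg\Phi$ solutions $q\in S$ outside a set of $\nu$-measure $O(\Phi^{-\alpha/4})$. Letting $\Phi\to\infty$ gives $\nu(\mathscr S_n(\psi))=1$.

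\begin{proof}[Proof of Lemma \ref{l6}]
Put $\tau_0=\alpha/(8n)$. By splitting $S$ in two, we may assume that either $K_q\le q^{\tau_0}$ for all $q\in S$, or $K_q>q^{\tau_0}$ for all $q\in S$. We have
$$
V=\sum_{q,q'\in S}\ \sum_{k,k'\ne0}\widehat g_{K_q}(k)\overline{\widehat g_{K_{q'}}(k')}\,\widehat\nu(qk-q'k')=V_0+V_1,
$$
where $V_0$ collects the terms with $k\wedge k'=0$.

\emph{Parallel frequencies.} With $F_k$ defined as in \S\ref{s3},
$$
V_0=\sum_{k\in\mathcal K}\sum_{m,m'}\widehat F_k(m)\overline{\widehat F_k(m')}\,\widehat\nu((m-m')k).
$$
The terms with $m=m'$ contribute $O(\Phi)$, by the calculation that gave \eqref{norms}. Define $p,r\in(1,2)$ by $\frac2p=1+\frac1{2n}$ and $\frac1r=1-\frac1{2n}$. By Young's inequality the other terms contribute at most
$$
\sum_{k\in\mathcal K}\omega(k)\|\widehat F_k\|_{\ell^p}^2,\qquad\text{where }\omega(k)=\Big(\sum_{j\ne0}|\widehat\nu(jk)|^r\Big)^{\frac1r}.
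$$
Since $n(1-\frac1p)=\frac n2-\frac14>1$, Minkowski's inequality gives
$$
\|\widehat F_k\|_{\ell^p}\ll\sum_{j\ne0}\Big(\sum_{q\in S,\ K_q\gg|jk|}K_q^{-np}\Big)^{\frac1p}\ll|k|^{\frac14-\frac n2}\Phi^{\frac1p}.
$$
By \eqref{orth} and Jensen's inequality, $\mathbb E\,\omega(k)\ll|k|^{-1}$. Thus $\sum_k\omega(k)|k|^{\frac12-n}$ is almost surely finite, and when it is, $V_0\ll\Phi^{1+\frac1{2n}}$ for all $S$ and $K_q$. This is acceptable.

\emph{Independent frequencies, $K_q\le q^{\tau_0}$.} By \eqref{wedge},
\begin{equation}\label{xi}
|qk-q'k'|^2\ge\frac{qq'|k\wedge k'|^2}{|k||k'|}.
\end{equation}
In the present case this is $\gg(qq')^{1/2}$. Since $\sum_k|\widehat g_K(k)|\ll1$, the first bound in \eqref{decay} gives
$$
V_1\ll\Big(\sum_{q\in S}q^{-\frac\alpha4}\Big)^2\le\Big(\sum_{q\in S}K_q^{-n}q^{-\frac\alpha8}\Big)^2\ll\Phi^{2-\frac\alpha4}.
$$
For the last step, split the sum at $q=\Phi$.

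\emph{Independent frequencies, $K_q>q^{\tau_0}$.} Put
$$
\Delta(q,K;q',K')=(KK')^{\frac n2}\sum_{k\wedge k'\ne0}\widehat g_K(k)\overline{\widehat g_{K'}(k')}\,\widehat\nu(qk-q'k').
$$
By Cauchy's inequality, $|V_1|\le\Phi(\sum|\Delta|^2)^{1/2}$, where the sum is over \emph{all} quadruples with $q^{\tau_0}<K\le q^\tau$ and $q'^{\tau_0}<K'\le q'^\tau$. This sum does not depend on $S$ or the $K_q$, so it suffices to show that its expectation is finite. By symmetry we may assume that $K'\le K$.

Write $q=at$ and $q'=bt$ with $\gcd(a,b)=1$. Two pairs $(k,k')$ giving the same value of $qk-q'k'$ differ by $(bj,aj)$, where $j\in\Z^n$ and $|j|\ll\min(K/b,K'/a)$. So each value is taken $O(1+(KK'/ab)^{n/2})$ times. By \eqref{orth} and \eqref{xi},
\begin{equation}\label{hs}
\mathbb E|\Delta|^2\ll\frac{1+(KK'/ab)^{n/2}}{qq'}\,(KK')^{1-n}\sum_{\substack{|k|\ll K,\ |k'|\ll K'\\k\wedge k'\ne0}}|k\wedge k'|^{-2}.
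\end{equation}

In the last sum we may restrict to primitive $k'$, at the cost of a factor $\sum j^{-2}$. Fix such a $k'$. For $s\ge1$ there are $O(Ks^{n-1})$ vectors $k$ within distance $s$ of the line $\R k'$. Hence those at distance at least $1$ contribute $O(|k'|^{-2}K^{n-2}\log K)$. For the others, $k\wedge k'$ is a non-zero integer point of norm at most $|k'|$ in a space of dimension $n-1$, and each such point arises $O(K/|k'|)$ times. They contribute $O(K|k'|^{n-4}\log K)$. Both amounts are $O(|k'|^{-1}K^{n-2}\log K)$. The sum in \eqref{hs} is therefore $O(K^{n-2}K'^{n-1}\log K)$.

Also $(KK')^{n/2}\le K^{1/8}(qq')^{1/2}$, by the definition of $\tau$. Consequently
$$
\mathbb E|\Delta|^2\ll\frac{\log K}K\left(\frac1{qq'}+\frac{K^{1/8}}{t(ab)^{(n+1)/2}}\right).
$$
As $q,q'\le K^{1/\tau_0}$, summing over $q$ and $q'$ gives $O(K^{-7/8}\log^2K)$. This is summable over the powers of two $K'\le K$, and the lemma follows.
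\end{proof}

\section{Further comments and questions}\label{s5}

We have not proved the conjecture for all non-degenerate manifolds. The number $9$ in Theorem \ref{t1} arises as follows. Lemma \ref{l4} needs \eqref{angle} with an exponent slightly below $n/4$, while for tangency codimension $c$ Theorem \ref{t4} supplies any exponent above $(2n-3)/(c-1)$.

By Dirichlet's principle, the exponent in Theorem \ref{t4} is optimal when $X=\C^N$ and $L$ has $c$ rows. It is unlikely to be optimal for the cone of decomposable vectors, which has dimension $2n-3$ but only about $H^n$ integer points of norm at most $H$. A volume heuristic suggests the exponent $n/(c-1)$, and this would replace $9$ by $6$ in our argument. Theorem \ref{t3} suggests that still less is needed.

\begin{qu}
Is every real analytic manifold of dimension $d<n$ and tangency codimension at least $2$ of Duffin--Schaeffer type?
\end{qu}

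Neither of our methods reaches curves. On a curve all gradients are parallel, so there is no analogue of \eqref{angle}. Moreover, the factor $|\xi|^{-2}$ in \eqref{orth} becomes $|\xi|^{-1}$, which is too weak for the last step of Lemma \ref{l6}.

\begin{qu}
Is the parabola of Duffin--Schaeffer type? Is almost every affine image of it?
\end{qu}

\begin{qu}
Under the hypothesis of Theorem \ref{t1}, does Jarn\'ik's theorem hold without monotonicity for the Hausdorff measures $\mathcal H^s$ with $s$ close to $d$?
\end{qu}

\end{document}
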